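\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ca}{\mathcal}
\newcommand{\V}{\ca{V}}
\newcommand{\W}{\ca{W}}
\newcommand{\Spc}{\ca{S}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\Op}{\mathbf{Op}}
\newcommand{\Red}{\mathbf{Red}}
\newcommand{\Alg}{\mathbf{Alg}}
\newcommand{\CAlg}{\mathbf{CAlg}}
\newcommand{\Coalg}{\mathbf{Coalg}}
\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\FunR}{\mathrm{Fun}^{\mathrm{R}}}
\newcommand{\FunL}{\mathrm{Fun}^{\mathrm{L}}}
\newcommand{\LaxR}{\mathrm{Lax}^{\mathrm{R}}}
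\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Nat}{\mathrm{Nat}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Mark}{\mathrm{Mark}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sw}{\triangleright}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Sweedler theory for little discs]{Sweedler theory for little discs: adjunctions between $E_n$-algebras and $E_m$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all adjunctions between $E_n$-algebras and $E_m$-algebras in stable presentably symmetric monoidal $\infty$-categories, for $n$ finite. In particular, every right adjoint from $E_n$-ring spectra to $E_m$-ring spectra is convolution with a unique $E_m$-coalgebra defined over an $E_\infty$-ring which parametrizes operad maps $E_m\to E_n$. For $m=n$ this identifies the universal Sweedler enrichment of $E_n$-rings. For $n-m\geq3$, the ring becomes over the integers the cochain algebra of the $(m+1)$-fold delooping of the space of long knots modulo immersions. The proof rests on a computation in the Sweedler theory of operads: the Sweedler product of any reduced Hopf cooperad with a little discs operad is an extension of scalars of that operad.
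\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{Vas}, $\V$-categories are shown to be enriched, tensored and cotensored in $\V$-cocategories. This is the many-object form of the \emph{Sweedler theory} of algebras and coalgebras \cite{Sweedler,AJ,HLV}, which is also available for algebras over an $\infty$-operad \cite{Peroux}. In each case the enrichment comes from convolution: a coalgebra $C$ determines an endofunctor $[C,-]$ of algebras, whose left adjoint is the \emph{Sweedler product} $C\sw-$.

These results do not say whether coalgebras are forced on us, or whether algebras admit a richer enrichment. A tensored and cotensored enrichment gives an action by left adjoints, so the question is to classify all adjunctions between categories of algebras. For associative algebras over a field this was done by Bergman and Hausknecht \cite{BH}: every right adjoint to rings has the form $A\mapsto[C,A]\times[D,A^\op]$ for two coalgebras $C$ and $D$. For commutative rings it is the study of birings \cite{TW}, where functors such as the Witt vectors do not come from convolution.

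Here we solve this problem for algebras over the little discs operads. Let $1\leq m\leq\infty$ and $1\leq n<\infty$. We define an $E_\infty$-ring spectrum $R_{m,n}$ and prove that for all stable presentably symmetric monoidal $\infty$-categories $\V$ and $\W$ there is an equivalence
\begin{equation}\label{eq:main}
\FunR\big(\Alg_{E_n}(\V),\Alg_{E_m}(\W)\big)\;\simeq\;\LaxR_{E_m}\big(\V,\Mod_{R_{m,n}}(\W)\big),
\end{equation}
see Theorem~\ref{thm:main}. On the left are all right adjoints, and on the right are the right adjoints equipped with a lax $E_m$-monoidal structure. When $\W$ is the $\infty$-category of spectra, the latter are the $E_m$-coalgebras in $\V$ over $R_{m,n}$. Two kinds of functors on the left are evident, namely convolutions and restrictions along operad maps $E_m\to E_n$. The theorem says that every right adjoint is a combination of the two, in which the operad map is allowed to vary over the coalgebra.

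Indeed, $R_{m,n}$ is the ring of functions on an affine scheme of operad maps from $E_m$ to $E_n$. One finds $R_{1,1}\simeq\Sph\times\Sph$, which accounts for the two coalgebras of Bergman and Hausknecht. For $n\geq2$ this scheme is much larger. The Grothendieck--Teichm\"uller group occurs among the rational points of $R_{2,2}$, by \cite{Fresse}. For $n-m\geq3$ we show that $\ZZ\otimes R_{m,n}$ is the cochain algebra of the derived mapping space $\Map(E_m,E_n)$, whose $(m+1)$-fold loop space is the space of long knots $\RR^m\hookrightarrow\RR^n$ modulo immersions \cite{BW}.

The tool we use is Sweedler theory one level up, for operads and cooperads. Such a theory is anticipated in \cite{Vas}, and forms of it are developed in \cite{LV,LeGrignou}; the related inner cohomomorphism operads appear in \cite{BM}. We first reduce the classification to the Sweedler product of $E_m$ with the cooperad dual to $E_n$. The central result, Theorem~\ref{thm:sweedler}, then states that for \emph{every} reduced Hopf cooperad $C$ in spectra,
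\begin{equation}\label{eq:sweedler}
C\sw E_m\;\simeq\;\widehat C(E_m)\otimes E_m
\end{equation}
for an $E_\infty$-ring $\widehat C(E_m)$. Sweedler products are normally very large, since they are defined by generators and relations. Formula \eqref{eq:sweedler} says that for little discs nothing but scalars is added. We prove it by writing the Sweedler product as a coend over trees, and comparing this coend with an open cover of a space of configurations by the ways in which points cluster.

Several ingredients are due to others. The reduction in Section~\ref{sec:adjoints} adapts work of Heuts and Land \cite{HL}, who computed the costabilization of $E_n$-algebras and used Euler classes to recover the stable $E_n$-operad from its monad. The coend is an operadic analogue of Tambara's description of universal coacting algebras \cite{Tambara}, and categories of trees are used to study operadic mapping spaces in \cite{BD}. The connectivity estimate in Section~\ref{sec:ring} is that of G\"oppl and Weiss \cite{GW}. The closest precursor of \eqref{eq:sweedler} that we know is rational and infinitesimal: the full hairy graph complex, which governs deformations of $E_m\to E_n$ as a map of chain operads, is a completed symmetric algebra on the complex governing the topological mapping space \cite{FTW}.

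The paper is arranged as follows. Section~\ref{sec:prelim} fixes the conventions on operads and trees. Section~\ref{sec:sweedler} treats Sweedler products with an arbitrary operad and relates them to adjoint functors. Section~\ref{sec:discs} specializes to little discs: it proves \eqref{eq:sweedler}, describes the rings $R_{m,n}$, and ends with the classification and the universal enrichment.

\section{Preliminaries}\label{sec:prelim}

From now on `category' means $\infty$-category, and limits, colimits and algebraic structures are homotopy coherent, as in \cite{HTT,HA}. We write $\Spc$ and $\Sp$ for spaces and spectra, $\Sph$ for the sphere spectrum, and $\DD X=\Sph^X$ for the dual of a finite complex $X$.

\subsection{Operads and their algebras}\label{sec:operads}

Operads are symmetric and have one colour. Let $\mathbb O$ be the coloured operad in sets whose algebras are operads, and $\mathbb O^+$ the one whose algebras are pairs of an operad and an algebra over it. For a symmetric monoidal category $\V$, let $\Op(\V)$ be the category of $\mathbb O$-algebras in $\V$. A \emph{cooperad} in $\V$ is an operad in $\V^\op$. For $Q\in\Op(\V)$, the category $\Alg_Q(\V)$ is the fibre of $\Alg_{\mathbb O^+}(\V)\to\Op(\V)$ over $Q$.

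Lax symmetric monoidal functors therefore preserve operads and their algebras. In particular the aritywise tensor product $Q\otimes Q'$ of operads is an operad. A commutative algebra $R$ gives a constant operad, so that $R\otimes Q$ is defined. If $\V$ is presentably symmetric monoidal, operads in spaces are regarded as operads in $\V$ by tensoring with the unit, and so are operads in spectra if $\V$ is stable.

We use the following standard facts for presentably symmetric monoidal $\V$; see \cite[\S\S3.1--3.2]{HA} and \cite{CH,Hau,GHK}.
\begin{enumerate}
\item[(O1)] $\Op(\V)$ is presentable, with limits and sifted colimits computed aritywise. The free operad on objects $G_i$ placed in arities $j_i$ is a coproduct, over planar trees with numbered leaves and vertices labelled by the indices $i$, of the corresponding tensor products of the $G_i$.
\item[(O2)] $\Alg_Q(\V)$ is monadic over $\V$, with monad $X\mapsto\coprod_j(Q(j)\otimes X^{\otimes j})_{h\Sigma_j}$. For an operad in spaces it is the category of algebras of \cite{HA}.
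\item[(O3)] If $Q$ is free on the $G_i$, then $\Alg_Q(\V)$ is the category of objects $X$ with maps $G_i\otimes X^{\otimes j_i}\to X$. Moreover $Q\mapsto\Alg_Q(\V)$ takes sifted colimits to limits, because sifted colimits of $\mathbb O^+$-algebras are computed colour by colour.
\end{enumerate}
By (O1), the finitely generated free operads in spaces are discrete. They form an ordinary category $\Op_0$, and $\Op(\Spc)$ is its free completion $\ca P_\Sigma(\Op_0)$ under sifted colimits. For $\V$ stable, $R$ an $E_\infty$-ring and $P\in\Op(\Spc)$, the forgetful functor from $R$-modules induces
\begin{equation}\label{eq:scalars}
\Alg_P(\Mod_R(\V))\simeq\Alg_{R\otimes P}(\V),
\end{equation}
since both sides are monadic over $\V$ and their free algebras agree by (O2).

\subsection{Reduced operads}\label{sec:reduced}

An operad $Y$ in sets or topological spaces is \emph{reduced} if $Y(0)$ and $Y(1)$ are single points. Let $\Red_0$ be the ordinary category of finitely generated free reduced operads in sets, with generators of arities at least $2$, and let $\Red=\ca P_\Sigma(\Red_0)$. A reduced topological operad $Y$ defines the object $K\mapsto\Map(K,Y)$ of $\Red$. Reduction is a coproduct-preserving functor $\kappa\colon\Op_0\to\Red_0$. It induces an adjunction $\kappa_!\dashv\kappa^*$, where $\kappa^*\colon\Red\to\Op(\Spc)$ is the forgetful functor, usually omitted from the notation.

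A \emph{shape} on a finite set $A$ with $|A|\geq2$ is a family $\sigma$ of nonempty subsets which contains $A$ and all singletons, and any two members of which are nested or disjoint. For $S\in\sigma$ let $\inn(S)$ be the set of maximal proper subsets of $S$ in $\sigma$. For $Y\in\Red$ put
\[
Y(\sigma)=\prod_{S\in\sigma,\;|S|\geq2}Y(\inn(S)).
\]
Composition gives maps $Y(\sigma)\to Y(\sigma')$ for $\sigma\supseteq\sigma'$, and the least shape gives $Y(A)$.

Free reduced operads have the usual description \cite{Fresse}. An element of $K(A)$ consists of a shape $\sigma$ and, for each $S\in\sigma$ with $|S|\geq2$, a generator of $K$ with an injection of $\inn(S)$ into its inputs. The remaining inputs are filled by the nullary operation. Thus $K(\sigma)\subseteq K(A)$ is the set of elements whose shape contains $\sigma$.

For finite $m$ we let $E_m$ be the Fulton--MacPherson operad, a reduced model of the little $m$-discs operad \cite{Salvatore}. For $r\geq2$ the space $E_m(r)\simeq\Conf_r(\RR^m)$ is a compact manifold with corners of dimension $m(r-1)-1$, with a free $\Sigma_r$-action. Its faces are the $E_m(\sigma)$. We put $E_\infty=\colim_mE_m$.

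\subsection{Trees}\label{sec:trees}

A \emph{tree with $k$ leaves} is a finite poset $T$ of \emph{edges} with a greatest element, the \emph{root}, such that the edges above any given edge form a chain, together with $k$ distinct minimal edges numbered $1,\dots,k$, the \emph{leaves}. Each edge which is not a leaf is the output of a \emph{vertex} $v$, whose set $\inn(v)$ of inputs consists of the edges immediately below it. This set may be empty.

We write $e\perp f$ if $e$ and $f$ are incomparable. If $e\perp f$, $e'\leq e$ and $f'\leq f$, then $e'\perp f'$. Every nonempty set of edges has a join, which is already the join of two of its members.

Let $\T_k$ be the category of trees with $k$ leaves and maps preserving $\leq$, $\perp$, the root and each leaf. A morphism $g\colon T\to T'$ is the same as a presentation of $T'$ as the result of substituting a tree into each vertex of $T$. The tree substituted into $v$ is the part of $T'$ between the images of the output and the inputs of $v$.

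Let $F_T\in\Op_0$ be free on the vertices of $T$, and let $K_T=\kappa F_T$. Substitution makes both functorial in $T\in\T_k$. For $P\in\Op(\Spc)$ we obtain a presheaf
\[
P(T)=\Map(F_T,P)=\prod_vP(\inn(v))
\]
on $\T_k$, with compatible composition maps $P(T)\to P(k)$.

\section{Sweedler products of operads}\label{sec:sweedler}

In this section $P$ is an arbitrary operad in spaces. We give a formula for its Sweedler products, and show that one of them governs the right adjoints from $E_n$-algebras to $P$-algebras.

\subsection{Convolution and Hopf cooperads}\label{sec:hopf}

Let $\V$ be presentably symmetric monoidal. The functor $\Map\colon\V^\op\times\V\to\Spc$ is lax symmetric monoidal. Hence a cooperad $C$ and an operad $Q$ in $\V$ have a \emph{convolution operad} in spaces,
\[
[C,Q](j)=\Map(C(j),Q(j)).
\]
By (O1), $[C,-]$ is accessible and preserves limits.

\begin{defi}
The \emph{Sweedler product} $C\sw-\colon\Op(\Spc)\to\Op(\V)$ is the left adjoint of $[C,-]$.
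\end{defi}

If $P$ is free on generators of arities $j_i$, then by adjunction $C\sw P$ is free on the objects $C(j_i)$. It follows that for a symmetric monoidal left adjoint $f\colon\V\to\V'$, the natural map
\begin{equation}\label{eq:basechange}
(fC)\sw P\longrightarrow f(C\sw P)
\end{equation}
is an equivalence: this holds for $P\in\Op_0$, and both sides preserve sifted colimits.

\begin{defi}
A \emph{reduced Hopf cooperad} in $\V$ is a symmetric monoidal functor $C\colon(\Red_0,\sqcup)\to\V$.
\end{defi}

The objects $K_j\in\Red_0$ corepresenting $Y\mapsto Y(j)$ form a cooperad in $(\Red_0,\sqcup)$. So the commutative algebras $C(j)=C(K_j)$ form a cooperad with $C(0)=C(1)=1$, again denoted by $C$. Our main example is $\DD E_n$, the functor $K\mapsto\DD\Map(K,E_n)$ to spectra, for $n$ finite.

There is also a universal example. Let $\ca U$ be the category of presheaves of spaces on $\Red_0$, with Day convolution. The Yoneda embedding $y$ is a reduced Hopf cooperad in $\ca U$, and every $C$ extends along $y$ to a symmetric monoidal left adjoint $\widehat C\colon\ca U\to\V$.

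On $\Red\subseteq\ca U$, Day convolution is the coproduct of $\Red$, since the two agree on representables and preserve sifted colimits. Thus every $Y\in\Red$ is a commutative algebra in $\ca U$, and $\widehat C$ restricts to a functor $\Red\to\CAlg(\V)$. This functor preserves finite coproducts and sifted colimits, hence all colimits. Consequently
\begin{equation}\label{eq:points}
\Map_{\CAlg(\V)}(\widehat C(Y),B)\simeq\Map_{\Red}\big(Y,\Map_{\CAlg(\V)}(C(-),B)\big).
\end{equation}

\subsection{A formula in terms of trees}

For $Y\in\Red$, a point of $Y(T)$ has a composite in $Y(k)$, and it also classifies a map $K_T\to Y$. Together these give a map in $\ca U$
\begin{equation}\label{eq:ev}
\ev\colon\int^{T\in\T_k}Y(T)\times K_T\longrightarrow Y(k)\times Y.
\end{equation}

\begin{prop}\label{prop:trees}
For $Y\in\Red$ there is a natural map $y\sw\kappa^*Y\to Y\otimes\kappa^*Y$ of operads in $\ca U$, which in arity $k$ is equivalent to \eqref{eq:ev}.
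\end{prop}

\begin{proof}
Regard the commutative algebra $Y$ as a constant operad in $\ca U$. Then $[y,Y]\simeq\kappa^*Y$, because this is clear for $Y\in\Red_0$ and both sides preserve sifted colimits. For any $P\in\Op(\Spc)$ we therefore have a map
\[
P\longrightarrow\kappa^*\kappa_!P\times P\simeq[y,\kappa_!P]\times P\longrightarrow[y,\kappa_!P\otimes P].
\]
Let $\varphi_P\colon y\sw P\to\kappa_!P\otimes P$ be its adjoint. We claim that in arity $k$ it is equivalent, naturally in $P$, to the map
\[
\psi_P\colon\int^{T\in\T_k}P(T)\times K_T\longrightarrow P(k)\times\kappa_!P
\]
defined as in \eqref{eq:ev}. The proposition follows on taking $P=\kappa^*Y$ and composing with the counit $\kappa_!\kappa^*Y\to Y$.

The sources and the target preserve sifted colimits in $P$, so it suffices to prove the claim on $\Op_0$. For $P\in\Op_0$, an element $x\in P(k)$ is a tree $T_x$ with vertices labelled by generators. By (O1),
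\[
(y\sw P)(k)=\coprod_{x\in P(k)}K_{T_x}.
\]
A map $f\colon P\to P'$ acts through the substitutions $T_x\to T_{f(x)}$. On the summand $x$, the map $\varphi_P$ is given by the labelling $K_{T_x}\to\kappa P$.

An element of $P(T)$ with composite $x$ is the same as a morphism $T\to T_x$. Hence the presheaf $P(-)$ on $\T_k$ is the coproduct of the presheaves represented by the $T_x$. So the source of $\psi_P$ is the same coproduct, with the same functoriality and the same map to $P(k)\times\kappa P$. All these presheaves are discrete, so there is no further coherence to check.
\end{proof}

\subsection{Right adjoints defined on \texorpdfstring{$E_n$}{En}-algebras}\label{sec:adjoints}

Let $\V$ and $\W$ be stable presentably symmetric monoidal and let $1\leq n<\infty$. Write $\ca A=\Alg_{E_n}(\V)$ and let $U\colon\ca A\to\V$ be the forgetful functor. The next lemma follows Heuts and Land: part (1) is a form of their computation of the costabilization, and part (2) uses their Euler class argument.

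\begin{lem}\label{lem:linear}\hfill
\begin{enumerate}
\item Every right adjoint $G\colon\ca A\to\W$ is equivalent to $LU$ for a right adjoint $L\colon\V\to\W$.
\item For $j\geq0$ and right adjoints $L_1,\dots,L_j,L\colon\V\to\W$, the action of $E_n(j)$ on algebras induces an equivalence
\[
\Nat_{\V^j}\Big(\bigotimes_iL_iX_i,\;L\big(E_n(j)\otimes\bigotimes_iX_i\big)\Big)\longrightarrow\Nat_{\ca A}\Big(\bigotimes_iL_iU,\;LU\Big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\mathrm{tr}$ be the functor sending $X\in\V$ to the trivial augmented algebra $1\oplus X$; it is a right adjoint. By \cite[Cor.~2.12]{HL}, an augmented $E_n$-algebra $B$ with augmentation ideal $I$ satisfies $\Omega^nB\simeq\mathrm{tr}(\Omega^nI)$, naturally in $B$. The functor $\bar G(B)=\mathrm{fib}(G(B)\to G(1))$ on augmented algebras is a right adjoint, and $\bar G(1\times A)\simeq G(A)$. Therefore
\[
\Omega^nG(A)\simeq\bar G(\Omega^n(1\times A))\simeq\bar G\,\mathrm{tr}(\Omega^nUA)\simeq\Omega^n\bar G\,\mathrm{tr}(UA).
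\]
As $\W$ is stable, we can take $L=\bar G\circ\mathrm{tr}$.

(2) The functor $A\mapsto(UA,\dots,UA)$ has a left adjoint, sending $(X_i)$ to the free algebra on $\bigoplus X_i$. So the target is the space of transformations from $\bigotimes L_iX_i$ to $L(\bigoplus_{d\in\mathbb N^j}G_d)$, where
\[
G_d=\big(\Conf_{|d|}(\RR^n)\otimes X_1^{\otimes d_1}\otimes\dots\otimes X_j^{\otimes d_j}\big)_{h(\Sigma_{d_1}\times\dots\times\Sigma_{d_j})}.
\]
Our map is induced by the inclusion of the summand $d=(1,\dots,1)$. Divide the other $d$ into finitely many classes, according to the first $i$ with $d_i\neq1$ and to whether $d_i=0$ or $d_i\geq2$. Let $G'$ be the sum of the $G_d$ in one class. It suffices to show that $\Nat(\bigotimes L_iX_i,LG')$ is contractible.

If $d_i=0$, then $LG'$ is constant in $X_i$. Transformations into it are computed at the terminal object $X_i=0$, where the source vanishes.

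Suppose $d_i\geq2$. On functors $\V^j\to\W$ which vanish at $X_i=0$, consider the autoequivalence $\Theta H=\Omega^nH(\dots,\Sigma^nX_i,\dots)$ and the canonical transformation $\theta\colon H\to\Theta H$. It is invertible for $H=\bigotimes L_iX_i$. By naturality, composition with $\theta\colon LG'\to\Theta LG'$ is an equivalence on maps out of $\bigotimes L_iX_i$. So it is enough to show that $\theta$ is null on each $G_d$. There it is induced by the diagonal
\[
\Conf_{|d|}(\RR^n)_+\wedge S^n\longrightarrow\Conf_{|d|}(\RR^n)_+\wedge S^{nd_i}.
\]
Let $x\in(\RR^n)^{d_i}$ consist of the points of the configuration which belong to $X_i$. It does not lie on the diagonal, so translation by $tx$ for $t\in[0,\infty]$ is an equivariant nullhomotopy.
\end{proof}

To have Day convolution available, embed $\W$ in its Ind-completion $\widehat\W$ in a larger universe, in such a way that small colimits are preserved. Let $\ca D=\Fun(\V,\widehat\W)$ with the Day convolution $\circledast$ of \cite[\S2.2.6]{HA}. Maps $L_1\circledast\dots\circledast L_j\to L$ are transformations $\bigotimes L_iX_i\to L(\bigotimes X_i)$. For $Q\in\Op(\Sp)$, let $\Alg^{\mathrm R}_Q(\ca D)$ be the full subcategory of algebras whose underlying functor is a right adjoint $\V\to\W$.

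\begin{prop}\label{prop:reduction}
For every $P\in\Op(\Spc)$, the assignment $L\mapsto LU$ lifts to an equivalence
\[
\Alg^{\mathrm R}_{\DD E_n\sw P}(\ca D)\simeq\FunR\big(\Alg_{E_n}(\V),\Alg_P(\W)\big).
\]
\end{prop}

\begin{proof}
Give $\ca E=\Fun(\ca A,\widehat\W)$ the pointwise tensor product. The right side is the full subcategory of $\Alg_P(\ca E)$ on the algebras whose underlying functor is a right adjoint $\ca A\to\W$.

Composition $\ca D\times\Fun(\ca A,\V)\to\ca E$ is lax symmetric monoidal, and $U$ is an $E_n$-algebra in $\Fun(\ca A,\V)$. The unit of $\ca D$ is $\Map(1,-)\otimes1$. So if $L$ is a $Q$-algebra, then $LU$ is an algebra over $Q\otimes\Map(1,E_n\otimes1)$, and by restriction over $Q\otimes E_n$. Take $Q=\DD E_n\sw P$ and restrict further along the unit
\[
P\longrightarrow[\DD E_n,Q]\simeq\Omega^\infty(Q\otimes E_n).
\]
This defines a functor from the left side to the right side, natural in $P$.

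By (O3), both sides take sifted colimits in $P$ to limits. We may thus assume that $P$ is free on generators of arities $j_i$. The left side is then the category of right adjoints $L$ with maps $L^{\circledast j_i}\to E_n(j_i)\otimes L$. The right side is the category of right adjoints $G$ with maps $G^{\otimes j_i}\to G$. Since $E_n(j)$ is a finite complex and $L$ is exact, $E_n(j)\otimes L\simeq L(E_n(j)\otimes-)$, and our functor acts on the structure maps as in Lemma~\ref{lem:linear}(2).

On each side, a mapping space is the equalizer of two maps from a space of unary transformations to a product of spaces of $j_i$-ary transformations. Hence the functor is fully faithful by Lemma~\ref{lem:linear}(2). It is essentially surjective by parts (1) and (2) together.
\end{proof}

\section{Little discs and (co)algebras}\label{sec:discs}

We now take $P=E_m$. The first two subsections show that \eqref{eq:ev} is a homology isomorphism for this operad, and the last two draw the consequences.

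\subsection{Marked trees and configurations}\label{sec:marked}

Fix a finite $m\geq1$, an integer $k\geq0$ and a finite set $A\supseteq\{1,\dots,k\}$. A \emph{marking} of $T\in\T_k$ is a function $\mu\colon A\to T$ which sends $1,\dots,k$ to the corresponding leaves. Its \emph{pattern} is the ternary relation
\[
\rho(T,\mu)=\{(a,b,c)\in A^3\mid(\mu a\vee\mu b)\perp\mu c\}.
\]
A morphism of marked trees $(T,\mu)\to(T',\mu')$ is a morphism $g\colon T\to T'$ with $\mu'\leq g\mu$. Patterns can only increase along morphisms.

There is a metric counterpart. Let $0<\eps<1$, and call $p\colon A\to\RR^m$ a \emph{configuration} if $p_1,\dots,p_k$ are distinct; other points may coincide. Put
\[
\rho_\eps(p)=\{(a,b,c)\in A^3\mid|p_a-p_b|<\eps|p_a-p_c|\}.
\]
Both relations express that $a$ and $b$ are close together as seen from $c$.

\begin{lem}\label{lem:clusters}
For each $\eps$ there is $\delta>0$ such that every configuration $p$ admits a pattern $\rho$ with $\rho_\delta(p)\subseteq\rho\subseteq\rho_\eps(p)$.
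\end{lem}

\begin{proof}
We may assume $A\neq\emptyset$. Call a nonempty $S\subseteq A$ a \emph{cluster} if $S=A$ or $\diam p(S)<\eps\dist(p(S),p(A\setminus S))$. Two clusters $S,S'$ are nested or disjoint. Otherwise, elements $a\in S\cap S'$, $b\in S\setminus S'$ and $c\in S'\setminus S$ would give $|p_a-p_b|<\eps|p_a-p_c|<\eps^2|p_a-p_b|$. So the clusters form a tree, whose minimal edges are the nonempty fibres of $p$. Mark it by sending $a$ to its fibre, and let $\rho$ be the pattern. Then $(a,b,c)\in\rho$ if and only if some cluster contains $a$ and $b$ but not $c$. This gives $\rho\subseteq\rho_\eps(p)$.

Put $\eta=\eps/3$ and $\delta=\eta^{|A|}$. Let $(a,b,c)\in\rho_\delta(p)$ and $d=|p_a-p_c|$. One of the $|A|$ annuli $\eta^{i+1}d\leq|x-p_a|<\eta^id$, for $0\leq i<|A|$, contains no point of $p$. The points which it surrounds include $p_a$ and $p_b$ but not $p_c$. They form a cluster, because $2\eta\leq\eps(1-\eta)$.
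\end{proof}

Discs relate the two notions. Let $D_\eps(T)$ be the space of families $(D_e)_{e\in T}$ of open round discs in $\RR^m$ such that $D_e\subseteq D_f$ for $e\leq f$, and
\[
\diam D_e+\diam D_f<\eps\dist(D_e,D_f)\quad\text{for }e\perp f.
\]
This is a presheaf on $\T_k$. A point consists of a root disc and, at each vertex, a little discs operation satisfying the displayed condition. For given distinct centres, the allowed radii of such an operation form a nonempty convex set. Hence $D_\eps(T)\simeq E_m(T)$, naturally in $T$ and $\eps$.

Let $D_\eps(T,\mu)$ be the space of such families together with points $p_a\in D_{\mu a}$ for $a\in A$. It is a presheaf on marked trees, and the projection to $D_\eps(T)$ is an equivalence. The configuration $p$ satisfies $\rho(T,\mu)\subseteq\rho_\eps(p)$.

Let $\Gamma$ be an \emph{up-set}, meaning a set of ternary relations on $A$ which is closed under enlarging a relation. Define
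\[
N_\eps(\Gamma)=\colim_{\rho(T,\mu)\in\Gamma}D_\eps(T,\mu),\qquad W_\eps(\Gamma)=\{p\mid\rho_\eps(p)\in\Gamma\}.
\]
The colimit is over the opposite of a full subcategory of marked trees, and $W_\eps(\Gamma)$ is an open set of configurations. Forgetting the discs gives a map $N_\eps(\Gamma)\to W_\eps(\Gamma)$, natural in $\eps$ and $\Gamma$.

Let $\Mark_\Gamma(T)$ be the poset of markings of $T$ with pattern in $\Gamma$. The subcategory above is the Grothendieck construction of $T\mapsto\Mark_\Gamma(T)^\op$, so
\begin{equation}\label{eq:N}
N_\eps(\Gamma)\simeq\int^{T\in\T_k}E_m(T)\times|\Mark_\Gamma(T)|.
\end{equation}
In particular, this space does not depend on $\eps$.

We first treat the up-set $\langle\rho\rangle$ generated by one pattern $\rho$. Deleting an unmarked minimal edge other than the root does not change the pattern, and neither does collapsing a vertex with one input. So $\rho=\rho(V,\nu)$ for a marked tree in which no vertex has exactly one input, and every edge other than the root lies above or at a mark. We call such a marked tree \emph{minimal}.

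\begin{lem}\label{lem:principalN}
If $(V,\nu)$ is minimal with pattern $\rho$, the canonical map $D_\eps(V,\nu)\to N_\eps\langle\rho\rangle$ is an equivalence.
\end{lem}

\begin{proof}
Let $J(T)$ be the poset of maps $w\colon V\to T$ which preserve $\leq$, $\perp$ and the root, and send each leaf to an edge above or at the corresponding leaf. Sending $w$ to the marking which equals $w\nu$ outside $\{1,\dots,k\}$ defines a monotone map $J(T)\to\Mark_{\langle\rho\rangle}(T)$, natural in $T$.

This map has a left adjoint. Given $\mu$, put $w_\mu(e)=\bigvee_{\nu a\leq e}\mu a$ for each edge $e$ other than the root. Suppose $e\perp f$. The edge $w_\mu(e)$ is a join of two marks, so $\rho\subseteq\rho(T,\mu)$ gives $w_\mu(e)\perp\mu c$ whenever $\nu c\leq f$. Thus $w_\mu(f)\not\leq w_\mu(e)$, and by symmetry $w_\mu(e)\perp w_\mu(f)$. Hence $w_\mu\in J(T)$, and $w_\mu\leq w$ if and only if $\mu\leq w\nu$. We may therefore replace $\Mark_{\langle\rho\rangle}(T)$ by $J(T)$ in \eqref{eq:N}.

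Let $w_0\leq\dots\leq w_q$ be a chain in $J(T)$, and let $e<f$ be edges other than the root. We claim that $w_q(e)\leq w_0(f)$. These edges are comparable, as both lie above $w_0(e)$. By minimality there is $e'<f$ with $e'\perp e$. If $w_0(f)\leq w_q(e)$, then $w_0(e')$ would lie below both $w_q(e)$ and $w_q(e')$, which are incomparable. This proves the claim.

Form $V^q\in\T_k$ from $V$ by replacing each edge $e$ other than the root with a chain $e_0<\dots<e_q$, and then attaching a new leaf at the bottom of each former leaf. By the claim, the $q$-simplices of the nerve of $J(T)$ are exactly the morphisms $V^q\to T$. Consequently
\[
N_\eps\langle\rho\rangle\simeq\colim_{[q]\in\Delta^\op}E_m(V^q).
\]
The identity in $J(V)$ maps to $\nu$, and its degeneracies are the collapse maps $V^q\to V$. These induce equivalences $E_m(V)\to E_m(V^q)$ because $E_m(1)$ is a point.
\end{proof}

Call a map of systems of spaces $X_\eps\to Y_\eps$ a \emph{pro-equivalence} if for each $\eps$ there are $\delta\leq\eps$ and a map $Y_\delta\to X_\eps$ making both triangles commute up to homotopy. Such maps are closed under composition and finite products. They induce isomorphisms of homology pro-groups, as $\eps\to0$.

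\begin{lem}\label{lem:principalW}
If $(V,\nu)$ is minimal with pattern $\rho$, then $D_\eps(V,\nu)\to W_\eps\langle\rho\rangle$ is a pro-equivalence.
\end{lem}

\begin{proof}
We may assume $A\neq\emptyset$. Let $D'_\eps$ be the space of discs $(D_e)_{e\in V}$ with $D_e\subseteq D_f$ for $e\leq f$, and points $p_a\in D_{\nu a}$, such that
\begin{equation}\label{eq:convex}
\diam D_e<\eps|p_a-p_c|\quad\text{whenever }\nu a\leq e\perp\nu c.
\end{equation}
Then $D'_{\eps/4}\subseteq D_\eps(V,\nu)\subseteq D'_\eps$, where the first inclusion uses that every disc contains a marked point. So it suffices to consider the projection $D'_\eps\to W_\eps\langle\rho\rangle$. Its fibres are convex in terms of centres and radii.

Put $\delta=\eps/(4|V|)$ and let $p\in W_\delta\langle\rho\rangle$. Let $d_e$ be the diameter of $\{p_a\mid\nu a\leq e\}$, and let $h(e)$ be the number of edges $\leq e$. Take $D_e$ centred at a point of this set, with radius $h(e)(d_e+t)$ for some $t>0$. These discs are nested and contain their marked points. If $\nu a\leq e\perp\nu c$, then $d_e<2\delta|p_a-p_c|$, so \eqref{eq:convex} holds for small $t$.

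The same discs serve for all configurations near $p$. A partition of unity now gives a section $W_\delta\langle\rho\rangle\to D'_\eps$. The composite $D'_\delta\to W_\delta\langle\rho\rangle\to D'_\eps$ is homotopic to the inclusion along straight lines in the fibres.
\end{proof}

\begin{prop}\label{prop:NW}
For every up-set $\Gamma$, the map $N_\eps(\Gamma)\to W_\eps(\Gamma)$ induces an isomorphism of integral homology pro-groups.
\end{prop}

\begin{proof}
Let $\Gamma^\circ\subseteq\Gamma$ be generated by the patterns in $\Gamma$. Then $N_\eps(\Gamma^\circ)=N_\eps(\Gamma)$, and Lemma~\ref{lem:clusters} gives $W_\delta(\Gamma)\subseteq W_\eps(\Gamma^\circ)\subseteq W_\eps(\Gamma)$. So we may replace $\Gamma$ by $\Gamma^\circ$.

We use induction on the number of patterns in $\Gamma$. If there are none, both sides are empty. If there is a least one, the two preceding lemmas apply. Otherwise write $\Gamma^\circ=\Gamma_1\cup\Gamma_2$, where $\Gamma_1$ is generated by one of the inclusion-minimal patterns and $\Gamma_2$ by the others. Each of $\Gamma_1$, $\Gamma_2$ and $\Gamma_1\cap\Gamma_2$ contains fewer patterns than $\Gamma$.

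Both $N_\eps$ and $W_\eps$ take this union to a pushout. For $W_\eps$ it is an open cover. For $N_\eps$, a chain of morphisms of marked trees has its patterns in $\Gamma_i$ as soon as its first term does. The Mayer--Vietoris sequences and the five lemma finish the proof.
\end{proof}

\subsection{Sweedler products with \texorpdfstring{$E_m$}{Em}}

We keep $m$ finite until Theorem~\ref{thm:sweedler}. Let $A_1,\dots,A_r$ be finite sets with at least two elements each, where $r\geq0$. For a list $\sigma=(\sigma_1,\dots,\sigma_r)$ of shapes on them, write $Y(\sigma)=\prod_iY(\sigma_i)$. The functor $Y\mapsto Y(\sigma)$ is corepresented by an object of $\Red_0$, and every object of $\Red_0$ arises in this way from a list of least shapes. The value of \eqref{eq:ev} at this object, for $Y=E_m$, is
\[
\ev_\sigma\colon\int^{T\in\T_k}E_m(T)\times K_T(\sigma)\longrightarrow E_m(k)\times E_m(\sigma).
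\]

An \emph{antichain} in $T$ is a function $\mu\colon A_i\to T$ with $\mu a\perp\mu b$ for $a\neq b$. Its \emph{shape} consists of the nonempty sets $S_e=\{a\mid\mu a\leq e\}$ for $e\in T$. Let $\mu^+(a)$ be the greatest edge $e$ with $S_e=\{a\}$. Then $\mu^+\geq\mu$ is an antichain, and comparable antichains have the same $\mu^+$ and the same shape. So each component of the poset of antichains has a greatest element, and is contractible. Let $H_T(\sigma_i)$ be the set of components whose shape contains $\sigma_i$, and put $H_T(\sigma)=\prod_iH_T(\sigma_i)$.

An antichain determines an element of $K_T(A_i)$. Cut $T$ off at the edges $\mu a$, compose the generators at the remaining vertices, and put the nullary operation into all leaves other than the $\mu a$. Since $K_T(1)$ is a point, the result depends only on the component of $\mu$. It has the same shape as $\mu$. We obtain maps
\[
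H_T(\sigma)\longrightarrow K_T(\sigma),
\]
natural in $T$ and $\sigma$. They restrict to a bijection on the elements whose shapes are all least. Indeed, on either side such an element consists, for each $i$, of a vertex $v$ and an injection $A_i\to\inn(v)$.

\begin{lem}\label{lem:antichains}
For every $\sigma$, the composite
\[
\int^{T\in\T_k}E_m(T)\times H_T(\sigma)\longrightarrow\int^{T\in\T_k}E_m(T)\times K_T(\sigma)\xrightarrow{\;\ev_\sigma\;}E_m(k)\times E_m(\sigma)
\]
is an isomorphism on integral homology.
\end{lem}

\begin{proof}
Regard $\sigma_i$ as a tree with no leaves, marked by $A_i$ at its singletons. It is minimal; let $\rho_i\subseteq A_i^3$ be its pattern. A function $A_i\to T$ has pattern containing $\rho_i$ if and only if it is an antichain with shape containing $\sigma_i$.

Take $A=\{1,\dots,k\}\sqcup A_1\sqcup\dots\sqcup A_r$, and let $\Gamma$ consist of the relations containing every $\rho_i$. Then $|\Mark_\Gamma(T)|\simeq H_T(\sigma)$, so by \eqref{eq:N} the source of our map is $N_\eps(\Gamma)$. The conditions defining $W_\eps(\Gamma)$ involve each $A_i$ separately, so
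\[
W_\eps(\Gamma)=\Conf_k(\RR^m)\times\prod_iW_\eps\langle\rho_i\rangle,
\]
where the $i$th factor is formed for the set $A_i$ and no leaves. By Lemma~\ref{lem:principalW} and Proposition~\ref{prop:NW}, the source and the target of our map have isomorphic homology groups. These groups are finitely generated, so it is enough to find a section of the map.

Let $T_0$ be the tree whose root vertex has $r+1$ inputs, carrying a vertex with the $k$ leaves as inputs and the trees $\sigma_1,\dots,\sigma_r$. It has a tautological element of $H_{T_0}(\sigma)$. On the corresponding copy of $E_m(T_0)=E_m(r+1)\times E_m(k)\times E_m(\sigma)$, our map is the projection to the last two factors. Any point of $E_m(r+1)$ gives a section.
\end{proof}

\begin{prop}\label{prop:key}
Every $\ev_\sigma$ is an isomorphism on integral homology.
\end{prop}

\begin{proof}
It suffices to treat the lists $\sigma^0$ of least shapes, and we use induction on $\sum_i(|A_i|-2)$. For $\sigma\neq\sigma^0$, the map $\ev_\sigma$ is the one belonging to the least shapes on the sets $\inn(S)$, for the members $S$ of the $\sigma_i$ with $|S|\geq2$. The corresponding sum is smaller, so $\ev_\sigma$ is a homology isomorphism.

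Write $I(G)=\int^TE_m(T)\times G_T$ for a functor $G\colon\T_k\to\Spc$. By Lemma~\ref{lem:antichains}, $I(H(\sigma))\to I(K(\sigma))$ is a homology isomorphism for $\sigma\neq\sigma^0$. Let $\partial H_T$ and $\partial K_T$ be the colimits of $H_T(\sigma)$ and $K_T(\sigma)$ over these $\sigma$. Since $I$ preserves colimits, $I(\partial H)\to I(\partial K)$ is a homology isomorphism.

For an element of $K_T(\sigma^0)$, the poset of those $\sigma\neq\sigma^0$ for which it lies in $K_T(\sigma)$ is either empty or has a greatest member. So $\partial K_T$ is the subset of $K_T(\sigma^0)$ of elements whose shapes are not all least, and likewise for $\partial H_T$. The complements of these two subsets are in bijection. Hence
\[
K_T(\sigma^0)\simeq H_T(\sigma^0)\sqcup_{\partial H_T}\partial K_T
\]
is a pushout of spaces. It follows that $I(H(\sigma^0))\to I(K(\sigma^0))$ is a homology isomorphism, and Lemma~\ref{lem:antichains} for $\sigma^0$ completes the induction.
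\end{proof}

\begin{thm}\label{thm:sweedler}
Let $C$ be a reduced Hopf cooperad in a stable presentably symmetric monoidal category $\V$, and let $1\leq m\leq\infty$. There is an equivalence of operads in $\V$
\[
C\sw E_m\simeq\widehat C(E_m)\otimes E_m.
\]
\end{thm}

\begin{proof}
Apply $\widehat C$ to the map of Proposition~\ref{prop:trees} for $Y=E_m$. By \eqref{eq:basechange} we obtain a map of operads $C\sw E_m\to\widehat C(E_m)\otimes E_m$, which in arity $k$ is the image of \eqref{eq:ev}. As $\V$ is stable, $\widehat C$ factors through $\Sigma^\infty_+\colon\ca U\to\Fun(\Red_0^\op,\Sp)$. For finite $m$ this functor inverts \eqref{eq:ev}, by Proposition~\ref{prop:key}. The case $m=\infty$ follows by passing to the filtered colimit.
\end{proof}

\subsection{The ring of operad maps}\label{sec:ring}

\begin{defi}
For $1\leq m\leq\infty$ and $1\leq n<\infty$, let $R_{m,n}$ be the $E_\infty$-ring $\widehat C(E_m)$ for $C=\DD E_n$.
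\end{defi}

By \eqref{eq:points}, a map of $E_\infty$-rings $R_{m,n}\to B$ is a map of reduced operads from $E_m$ to the operad of $B$-points $j\mapsto\Map_{\CAlg}(\Sph^{E_n(j)},B)$. For $B=\QQ$ this operad is the Sullivan rationalization of $E_n$. The identity of $R_{m,n}$ gives a tautological map of operads in spectra $\tau\colon E_m\to R_{m,n}\otimes E_n$.

\begin{prop}\label{prop:ring}\hfill
\begin{enumerate}
\item $R_{1,1}\simeq\Sph\times\Sph$, and $R_{m,1}\simeq0$ for $m\geq2$.
\item If $n-m\geq3$, then $\ZZ\otimes R_{m,n}\simeq C^*(\Map_{\Red}(E_m,E_n);\ZZ)$ as $E_\infty$-algebras.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The spaces $E_1(j)$ are equivalent to the finite sets $\Sigma_j$. The functor $S\mapsto\Sph^S$ takes finite limits of finite sets to colimits of $E_\infty$-rings, so its extension to profinite sets takes all limits to colimits. Hence $R_{m,1}$ is its value on the profinite set of operad maps from $E_m$ to the associative operad. For $m=1$ there are two such maps, the identity and the reversal. For $m\geq2$ there are none, as $E_m(2)$ is connected.

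(2) Write $M(Y)=\Map_\Red(Y,E_n)$ and $C=\DD E_n$. By \eqref{eq:points} there is a natural map $\widehat C(Y)\to\Sph^{M(Y)}$. Fix a field $\FF$. Call $Y$ \emph{good} if $M(Y)$ is simply connected and of finite type, and $\FF\otimes\widehat C(Y)\to C^*(M(Y);\FF)$ is an equivalence. The initial object and the $K_r$ are good. By the Eilenberg--Moore theorem, a pushout $Y$ of good objects is good provided that $M(Y)$ is simply connected.

We describe a cell structure on $E_m$. Consider presheaves on the category of injections between finite sets with at least two elements. Let $F$ be left adjoint to the forgetful functor from $\Red$ to these presheaves. Let $\Lambda_r$ be represented by a set with $r$ elements, and let $\partial\Lambda_r$ consist of the injections which are not bijective. Then $F\Lambda_r=K_r$. Put
\[
B_{r,d}=F(S^{d-1}\times\Lambda_r\cup D^d\times\partial\Lambda_r)\longrightarrow F(D^d\times\Lambda_r)\simeq K_r.
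\]
By the description of free reduced operads, forgetting arity $0$ preserves colimits and turns $F$ into the free operad functor on symmetric sequences. So a pushout along $B_{r,d}\to K_r$ attaches a free $\Sigma_r$-cell of dimension $d$ in arity $r$ and leaves lower arities unchanged.

Suppose that $Y\to E_m$ is an equivalence in arities below $r$. Then it induces an equivalence on maps out of $B_{r,0}=F(\partial\Lambda_r)$. So a sphere in $Y(r)$ with a filling in $E_m(r)$ determines such a pushout over $E_m$. If $Y$ has only cells of arity below $r$, then $Y(r)$ is the colimit of the $Y(\sigma)$ over the shapes which are not least, and this is the boundary of $E_m(r)$. Inductively, $E_m$ is built from finitely many cells in each arity $r\geq2$, of dimensions $d\leq m(r-1)-1$.

The fibre $\Phi_r$ of $M(K_r)\to M(B_{r,0})$ is the total fibre of the cube $S\mapsto\Conf_S(\RR^n)$, for $S\subseteq\{1,\dots,r\}$. It is $(r-1)(n-2)$-connected \cite{MV,GW}. For the dimensions $d$ above,
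\[
(r-1)(n-2)-d\;\geq\;(r-1)(n-m-2)+1\;\geq\;r.
\]

Now $B_{r,0}$ is obtained from the initial object by finitely many pushouts along $B_{s,0}\to K_s$ with $s<r$. Each changes $M$ by a fibration with simply connected fibre $\Phi_s$, so $B_{r,0}$ is good by induction on $r$. Next, $B_{r,d+1}\simeq K_r\sqcup_{B_{r,d}}K_r$, and the fibre of $M(B_{r,d})\to M(B_{r,0})$ is $\Map(S^{d-1},\Phi_r)$. So $B_{r,d}$ is good for $d\leq m(r-1)-1$, by induction on $d$. Finally, attaching a cell of $E_m$ of arity $r$ changes $M$ by a fibration with $r$-connected fibre $\Omega^d\Phi_r$.

Thus every finite stage of $E_m$ is good, and the tower of mapping spaces is increasingly connected. Hence $E_m$ is good. As $M(E_m)$ has finite type, the cases $\FF=\QQ$ and $\FF=\FF_p$ imply the integral statement.
\end{proof}

\begin{rmk}
The space $\Map_\Red(E_m,E_n)$ is the usual derived space of operad maps \cite{Fresse,FTWsub}. For $n-m\geq3$, its $(m+1)$-fold loop space is the fibre of the map from smooth embeddings $D^m\to D^n$, standard near the boundary, to immersions \cite{BW}. At the other extreme, the homotopy classes of rational equivalences from $E_2$ to its rationalization form the Grothendieck--Teichm\"uller group $\mathrm{GT}(\QQ)$ \cite{Fresse}, which therefore embeds in $\pi_0\Map_\CAlg(R_{2,2},\QQ)$. We do not compute $R_{n,n}$ explicitly for $n\geq2$.
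\end{rmk}

\subsection{Classification of adjunctions and the universal enrichment}

Write $\LaxR_{E_m}(\V,\W)$ for the category of lax $E_m$-monoidal functors whose underlying functor is a right adjoint.

\begin{thm}\label{thm:main}
Let $\V$ and $\W$ be stable presentably symmetric monoidal categories, and let $1\leq m\leq\infty$ and $1\leq n<\infty$. There is an equivalence
\[
\LaxR_{E_m}\big(\V,\Mod_{R_{m,n}}(\W)\big)\simeq\FunR\big(\Alg_{E_n}(\V),\Alg_{E_m}(\W)\big).
\]
The functor corresponding to $L$ sends an algebra $A$ to an algebra with underlying object $L(A)$.
\end{thm}

\begin{proof}
Put $R=R_{m,n}$. By Proposition~\ref{prop:reduction} and Theorem~\ref{thm:sweedler}, the right side is $\Alg^{\mathrm R}_{R\otimes E_m}(\ca D)$. By \eqref{eq:scalars},
\[
\Alg_{R\otimes E_m}(\ca D)\simeq\Alg_{E_m}(\Mod_R(\ca D))\simeq\Alg_{E_m}\big(\Fun(\V,\Mod_R(\widehat\W))\big).
\]
The $E_m$-algebras for Day convolution are the lax $E_m$-monoidal functors \cite[\S2.2.6]{HA}. Finally, a functor to $\Mod_R(\W)$ is a right adjoint if and only if its composite to $\W$ is one.
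\end{proof}

Concretely, $L(A)$ is an algebra over $E_m\otimes R_{m,n}\otimes E_n$, and its $E_m$-structure is obtained by restricting along the diagonal of $E_m$ followed by $\mathrm{id}\otimes\tau$.

Now let $\W=\Sp$. A right adjoint $\V\to\Sp$ is the mapping spectrum $[C,-]$ out of a unique object $C\in\V$. By the Yoneda lemma, maps $[C,-]^{\circledast j}\to[C,-]$ are maps $C\to C^{\otimes j}$. So for an $E_\infty$-ring $R$, an object of $\LaxR_{E_m}(\V,\Mod_R(\Sp))$ is an object $C$ with coherent cooperations
\[
R\otimes E_m(j)\otimes C\longrightarrow C^{\otimes j}.
\]
We call it an \emph{$E_m$-coalgebra over $R$}, and write $\Coalg^R_{E_m}(\V)$ for the opposite of this category of functors. For $R=\Sph$ these are the usual $E_m$-coalgebras.

\begin{cor}\label{cor:universal}
Under the assumptions of Theorem~\ref{thm:main},
\[
\FunL\big(\Alg_{E_m}(\Sp),\Alg_{E_n}(\V)\big)\simeq\Coalg^{R_{m,n}}_{E_m}(\V).
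\]
In particular $\ca C=\Coalg^{R_{n,n}}_{E_n}(\Sp)$ is presentably monoidal, and $\Alg_{E_n}(\Sp)$ is enriched, tensored and cotensored in $\ca C$, with cotensors $[C,A]$. This enrichment is universal: any action of a presentably monoidal category $\ca K$ on $\Alg_{E_n}(\Sp)$ which preserves colimits in each variable is restricted along a unique monoidal left adjoint $\ca K\to\ca C$.
\end{cor}

\begin{proof}
Passing to adjoints in Theorem~\ref{thm:main} gives the equivalence. For a presentable category $\ca A$, the category $\FunL(\ca A,\ca A)$ with composition is the endomorphism algebra of $\ca A$ in presentable categories, which is the stated universal property \cite[\S4.7.1]{HA}. Its action on $\ca A$ has right adjoints in both variables, and these provide the hom-objects and the cotensors \cite[\S7.4]{GH}.
\end{proof}

\begin{rmk}
The assumption $n<\infty$ cannot be dropped. The forgetful functor from derived commutative rings to $E_\infty$-algebras over $\ZZ$ preserves limits and colimits \cite[\S4.2]{Raksit}. Composed with its right adjoint, it gives a right adjoint endofunctor of $E_\infty$-algebras whose underlying space is corepresented by the polynomial ring $\ZZ[x]$. For a functor of the form $LU$, the corepresenting algebra is free. But $\ZZ[x]$ is not a free $E_\infty$-algebra: its generating module would be a nonzero free abelian group, whose extended square is not discrete.
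\end{rmk}

\end{document}
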